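\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sy}{\mathcal{S}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Divisible Subgraphs and the Davenport Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph is \emph{$k$-divisible} if all of its degrees are multiples of $k$. In 1984 Alon, Friedland, and Kalai conjectured that every graph with $n$ vertices and more than $(k-1)n$ edges has a nonempty $k$-divisible subgraph, and they proved this when $k$ is a prime power. We show that it is false for every other $k\ge 2$. For each such $k$ we construct (i) \emph{simple bipartite graphs with at least $(k-1+\varepsilon)n$ edges and no nonempty $k$-divisible subgraph} and (ii) \emph{bipartite multigraphs with maximum degree $2k-1$, average degree more than $2k-2$, and no $k$-regular subgraph}. The second construction answers a question of Alon. Both come from a counterexample to the conjecture that the Davenport constant of $\Z_k^r$ equals $(k-1)r+1$. This formula fails for all large $r$ whenever $k$ is not a prime power; for example, it fails for $\Z_6^{1061}$.
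\end{abstract}

\section{Introduction}
\subsection{Divisible Subgraph Conjecture}

For an integer $k\ge 2$, a graph is \emph{$k$-divisible} if the degree of each vertex is a multiple of $k$. It is \emph{nonempty} if it has an edge. Our subject is a conjecture of Alon, Friedland, and Kalai~\cite{AFK} on how many edges force such a subgraph.

\begin{conjecture}[Divisible Subgraph Conjecture]\label{conj:AFK}
Every graph with $n$ vertices and more than $(k-1)n$ edges has a nonempty $k$-divisible subgraph.
\end{conjecture}

The coefficient $k-1$ cannot be lowered, as we see by replacing each edge of a tree with $k-1$ parallel edges. For $k=2$ the conjecture holds because the graph has a cycle. For $k=3$ it implies that adding an edge to a 4-regular graph always yields a graph with a 3-regular subgraph. The main evidence for it is the following theorem.

\begin{theorem}[Alon, Friedland, Kalai~\cite{AFK}]\label{thm:AFK}
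Conjecture~\ref{conj:AFK} holds when $k$ is a prime power. Hence, for such $k$, every graph with maximum degree at most $2k-1$ and average degree more than $2k-2$ has a $k$-regular subgraph.
\end{theorem}

For primes, the second statement is one of the standard applications of the Combinatorial Nullstellensatz, and Alon~\cite{Alon} records the question of whether it holds for every integer $k$. For general $k$, results on modulo orientations show that $O(kn)$ edges force a nonempty $k$-divisible subgraph; see Thomassen~\cite{Thomassen} and Jafari~\cite{Jafari}.

Theorem~\ref{thm:AFK} comes from zero-sum theory. A sequence in a finite abelian group $\Gamma$ is \emph{zero-sum free} if no nonempty subsequence sums to $0$. The \emph{Davenport constant} $D(\Gamma)$ is one more than the maximum length of such a sequence. Write $\Gamma=\Z_{n_1}\oplus\dots\oplus\Z_{n_r}$ with $1<n_1\mid\dots\mid n_r$. The $n_i$ are the \emph{invariant factors}, $r$ is the \emph{rank}, and $n_r$ is the \emph{exponent}. Let $D^*(\Gamma)=1+\sum_i(n_i-1)$. Taking $n_i-1$ copies of each generator shows that $D(\Gamma)\ge D^*(\Gamma)$. In 1969 Olson~\cite{Olson1,Olson2} proved that equality holds for $p$-groups and for groups of rank at most 2. The following extension has long been conjectured; see~\cite{AFK,GG,Girard}.

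\begin{conjecture}\label{conj:Dav}
For all $k\ge2$ and $r\ge 1$, we have $D(\Z_k^r)=(k-1)r+1$.
\end{conjecture}

Applied to the incidence vectors of the edges, Conjecture~\ref{conj:Dav} implies Conjecture~\ref{conj:AFK}. Girard~\cite{Girard} proved that $D(\Z_k^r)\sim kr$ when $r$ is fixed and $k\to\infty$. On the other hand, many groups satisfy $D>D^*$; see~\cite{GS,Liu,Mazur}. The closest of these to Conjecture~\ref{conj:Dav} are the groups $\Z_2\oplus\Z_{2n}^r$ with $n\ge3$ odd and $r\ge4$, found by Geroldinger, Liebmann, and Philipp~\cite{GLP}. As far as we know, both conjectures have been open for every $k$ that is not a prime power.

We prove that both are false for every such $k$.

\begin{theorem}\label{thm:divisible}
If $k\ge 2$ is not a prime power, then there exists $\varepsilon>0$ such that, for all large $n$, some simple bipartite graph with $n$ vertices and at least $(k-1+\varepsilon)n$ edges has no nonempty $k$-divisible subgraph.
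\end{theorem}

\begin{theorem}\label{thm:regular}
If $k\ge 2$ is not a prime power, then some bipartite multigraph with maximum degree $2k-1$ and average degree more than $2k-2$ has no $k$-regular subgraph.
\end{theorem}

\begin{theorem}\label{thm:davenport}
If $k\ge 2$ is not a prime power, then there exists $r_0$ such that
\[
D(\Z_k^r)\ge (k-1)r+1+\lfloor r/r_0\rfloor\qquad\text{for all } r\ge1 .
\]
Further, only finitely many finite abelian groups $\Gamma$ of exponent $k$ satisfy $D(\Gamma)=D^*(\Gamma)$.
\end{theorem}

So each of the two conjectures, and also the statement in Alon's question, holds precisely when $k$ is a prime power. In the appendix we show that for $k=6$ we can take $r_0=1061$.

\subsection{Weights and Contractible Configurations}

All graphs are finite and loopless. Parallel edges are allowed unless we call the graph simple. The numbers of vertices and edges of $G$ are $|G|$ and $\|G\|$, and $[k]=\{1,\dots,k\}$. With $k$ fixed, the \emph{weight} of $G$ is
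\[
w(G)=\|G\|-(k-1)|G|.
\]
We call $G$ \emph{$k$-free} if it has no nonempty $k$-divisible subgraph. Thus we seek a $k$-free graph of positive weight.

Our use of weights has a parallel in the work of Cranston and Li~\cite{CL} on modulo orientations of planar graphs. They use a weight, linear in the numbers of edges and vertices, whose change under contraction can be computed exactly. They then build a list of contractible configurations, each derived from earlier ones. The first is a pair of vertices joined by $k-1$ parallel edges, where $k\in\{5,7\}$. They contract these configurations to shrink a minimal counterexample. We instead insert configurations that leave the weight unchanged, and so build a counterexample. The next lemma is the simplest instance. Contracting its two new bundles of $k-1$ edges recovers the original graph.

\begin{lemma}\label{lem:split}
Let $v$ be a vertex of a graph $G$. Form $G'$ by adding vertices $u$ and $v'$, moving the ends of some edges from $v$ to $v'$, and joining $u$ to each of $v$ and $v'$ by $k-1$ parallel edges. Then $w(G')=w(G)$. If $G$ is bipartite, then so is $G'$, and if $G$ is $k$-free, then so is $G'$.
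\end{lemma}

\begin{proof}
We add 2 vertices and $2(k-1)$ edges, so the weight is unchanged. To extend a bipartition, put $v'$ in the part containing $v$ and put $u$ in the other part. Now let $G$ be $k$-free and let $F'$ be a $k$-divisible subgraph of $G'$. The edges of $F'$ that come from $G$ form a subgraph $F$ of $G$. Since $d_F(v)=d_{F'}(v)-d_{F'}(u)+d_{F'}(v')$, the graph $F$ is $k$-divisible, and hence has no edges. So $v$ and $v'$ each have degree at most $k-1$ in $F'$. These degrees must be 0, and thus $F'$ has no edges.
\end{proof}

\noindent
{\bf Outline of the Proofs.}
All three theorems follow from Theorem~\ref{thm:main}, which concerns linear constraints on $0/1$ variables. We begin with $k$ unconstrained variables. The congruence $x_1+\dots+x_k\equiv0\pmod k$ has just one nonzero solution, and we want to destroy it without losing weight. We give this solution the sign $+1$. One configuration replaces an unwanted solution by several signed ones. Because $k$ has two prime divisors, repeating this step can make the signs sum to 0. A second configuration then cancels unwanted solutions in pairs of opposite sign. Section~\ref{sec:groups} carries out this plan, and Section~\ref{sec:graphs} converts the result into graphs. We use neither planarity nor any theorem of~\cite{CL}.

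The two-step plan is modeled on the counterexamples to the topological Tverberg conjecture~\cite{Frick}. There \"Ozaydin~\cite{Ozaydin} showed that an algebraic obstruction vanishes away from prime powers, and Mabillard and Wagner~\cite{MW} showed how to cancel intersection points of opposite sign. Our signed count is the one in Olson's group ring argument~\cite{Olson1}. Our two types of constraint were suggested by the example in~\cite{GLP}, in which a few elements are repeated almost as often as their orders allow.

\section{Zero-Sum Free Sequences: Proof of Theorem~\ref{thm:davenport}}\label{sec:groups}
\subsection{Systems and Their Weights}

We first state our technical result and deduce Theorem~\ref{thm:davenport} from it. A \emph{form} is a linear combination of variables, with integer coefficients and no constant term. Forms are evaluated in $\Z$.

\begin{definition}
A \emph{system} $\Sy$ consists of finitely many variables and finitely many \emph{constraints}. Each constraint is either $L\ne1$, which has \emph{cost} 1, or $L\notin\{1,2\}$, which has \emph{cost} 2, where $L$ is a form. A \emph{solution} assigns 0 or 1 to each variable so that every constraint holds. The \emph{weight} $w(\Sy)$ is the number of variables minus the total cost of the constraints.
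\end{definition}

The zero assignment is a solution of every system.

\begin{theorem}\label{thm:main}
If $k\ge2$ is not a prime power, then there exist a system of weight $k$ and a form $L$ such that $L\not\equiv0\pmod k$ at every nonzero solution.
\end{theorem}

The costs are chosen so that each constraint can be enforced by a congruence with no loss of weight.

\begin{theorem}\label{thm:sequence}
If $k\ge 2$ is not a prime power, then there exists $s$ such that, for all integers $h_1,\dots,h_s\ge3$, the group $\Z_{h_1}\oplus\dots\oplus\Z_{h_s}\oplus\Z_k$ has a zero-sum free sequence of length $k+\sum_{i=1}^s(h_i-1)$.
\end{theorem}

\begin{proof}
Take the system and the form $L$ from Theorem~\ref{thm:main}. Let $s$ be the number of constraints, and let the $i$th constraint have form $L_i$ and cost $\gamma_i$. So there are $k+\sum_i\gamma_i$ variables. For each variable, our sequence contains the vector of its coefficients in $L_1,\dots,L_s,L$, reduced modulo $h_1,\dots,h_s,k$. For each $i\in[s]$, it also contains $h_i-1-\gamma_i$ extra copies of the $i$th unit vector. The length is as stated.

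Consider a subsequence with sum 0. Set a variable to 1 if its term is in the subsequence, and to 0 otherwise. Let $t_i$ be the number of extra copies of the $i$th unit vector that are used. Now $L\equiv0\pmod k$, and $L_i+t_i\equiv0\pmod{h_i}$ for each $i$. If $1\le L_i\le\gamma_i$, then $1\le L_i+t_i\le h_i-1$, which is impossible. So the assignment is a solution, and Theorem~\ref{thm:main} implies that it is zero. Hence $t_i\equiv0\pmod{h_i}$, which gives $t_i=0$ for each $i$. Thus the subsequence is empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:davenport}]
Zero-sum free sequences in $\Gamma_1$ and $\Gamma_2$ together form a zero-sum free sequence in $\Gamma_1\oplus\Gamma_2$. Let $r_0=s+1$. By Theorem~\ref{thm:sequence}, with each $h_i=k$, the group $\Z_k^{r_0}$ has a zero-sum free sequence of length $(k-1)r_0+1$. Write $\Z_k^r$ as a direct sum of $\lfloor r/r_0\rfloor$ copies of this group and some copies of $\Z_k$. In each of the latter, take $k-1$ copies of a generator. This proves the first statement.

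Now let $\Gamma$ have exponent $k$, so its last invariant factor is $k$. If at least $s$ other invariant factors are at least 3, then in the same way Theorem~\ref{thm:sequence} gives $D(\Gamma)>D^*(\Gamma)$.

Suppose instead that at least $t$ invariant factors equal 2, where $t=2^k-1-k$. (For earlier results on such groups, see~\cite{Liu,Mazur}.) The binary simplex code has length $2^k-1$ and dimension $k$, and each of its nonzero words has exactly $2^{k-1}$ ones. Take a parity-check matrix with $t$ rows, and append the coordinate $1\in\Z_k$ to each column. Since $k$ does not divide $2^{k-1}$, the columns form a zero-sum free sequence of length $t+k$ in $\Z_2^t\oplus\Z_k$. So again $D(\Gamma)>D^*(\Gamma)$.

Thus $D(\Gamma)=D^*(\Gamma)$ implies that $\Gamma$ has rank less than $s+t$, and this leaves only finitely many groups.
\end{proof}

\subsection{Neutral Configurations}

An \emph{extension} $\Sy'$ of a system $\Sy$ is formed by adding variables and constraints. Every solution of $\Sy'$ restricts to a solution of $\Sy$. So any statement about all solutions of $\Sy$ remains true in $\Sy'$. We will never need to know that a solution of $\Sy$ extends to $\Sy'$.

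\begin{definition}
An extension $\Sy'$ of $\Sy$ is \emph{neutral} if $w(\Sy')=w(\Sy)$ and the only solution of $\Sy'$ that vanishes on the variables of $\Sy$ is the zero solution. A \emph{bit} of a system is a form that takes the value 0 or 1 at every solution.
\end{definition}

A neutral extension of a neutral extension is neutral. We build everything from one configuration, which has five variables and four constraints. It copies two bits unless both equal 1, and in that case it turns off at least one of them.

\begin{lemma}\label{lem:pair}
Let $a$ and $b$ be bits of a system. Some neutral extension has bits $a'$ and $b'$ such that the following hold at every solution.
\begin{itemize}
\item[(a)] If $(a,b)\ne(1,1)$, then $(a',b')=(a,b)$.
\item[(b)] If $(a,b)=(1,1)$, then $(a',b')\ne(1,1)$.
\end{itemize}
In particular, $a'\le a$ and $b'\le b$.
\end{lemma}

\begin{proof}
Add variables $a',b',u_2,u_3,u_4$, and write $(s_1,s_2,s_3,s_4)=(a,b',a',b)$. Add the constraints
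\[
u_i+s_i-s_{i-1}\ne1\quad\text{for } i\in\{2,3,4\},\qquad\text{and}\qquad s_1+u_2+u_3+u_4\notin\{1,2\}.
\]
Their total cost is 5, so the weight is unchanged. Fix a solution. By the first three constraints, $u_i=0$ when $s_{i-1}=s_i$, and $u_i=1$ when $(s_{i-1},s_i)=(0,1)$.

Suppose that the ones in the word $s_1s_2s_3s_4$ occupy a nonempty interval $\{p,\dots,q\}$. If $p=1$, then $s_1=1$. If $p>1$, then $s_1=0$ and $u_p=1$. In both cases every other $u_i$ is 0, except possibly $u_{q+1}$ when $q<4$. So $s_1+u_2+u_3+u_4\in\{1,2\}$, which violates the last constraint. This excludes ten words, and leaves only
\[
0000,\qquad 1010,\qquad 0101,\qquad 1001,\qquad 1011,\qquad 1101 .
\]
The first three have $(a',b')=(a,b)\ne(1,1)$. The last three have $(a,b)=(1,1)$ and $(a',b')\ne(1,1)$. This proves (a) and (b).

Finally, if all old variables are 0, then $a=b=0$. So the word is $0000$, and each $u_i$ is 0. Hence the extension is neutral.
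\end{proof}

Next we convert a conjunction of $d$ bits into a disjunction. It is crucial that the number of bits does not grow.

\begin{lemma}\label{lem:and}
Let $a_1,\dots,a_d$ be bits of a system, where $d\ge1$. Some neutral extension, with $4\binom d2$ new constraints, has bits $y_1,\dots,y_d$ such that, at every solution,
\[
(y_1,\dots,y_d)\ne(0,\dots,0)\quad\text{if and only if}\quad a_1=\dots=a_d=1 .
\]
\end{lemma}

\begin{proof}
We use induction on $d$. When $d=1$, let $y_1=a_1$. When $d\ge2$, let $z_1,\dots,z_{d-1}$ be the bits given by the induction hypothesis for $a_1,\dots,a_{d-1}$. Let $b_0=a_d$. For $i=1,\dots,d-1$ in turn, apply Lemma~\ref{lem:pair} to the pair $(z_i,b_{i-1})$, and call the resulting pair $(z_i',b_i)$. This adds $4(d-1)$ constraints. Let
\[
y_i=z_i-z_i'\quad\text{for } i<d,\qquad\text{and}\qquad y_d=b_0-b_{d-1}.
\]
These are bits, since $z_i'\le z_i$ and $b_0\ge b_1\ge\dots\ge b_{d-1}$.

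Fix a solution. If some $a_j$ is 0, then either $b_0=0$ or every $z_i$ is 0. So no pair $(z_i,b_{i-1})$ equals $(1,1)$, and Lemma~\ref{lem:pair}(a) shows that every $y_i$ is 0. Suppose instead that every $a_j$ is 1, and choose the least $i$ with $z_i=1$. Lemma~\ref{lem:pair}(a) gives $b_{i-1}=b_0=1$. Now Lemma~\ref{lem:pair}(b) gives $z_i'=0$ or $b_i=0$. Thus $y_i=1$ or $y_d=1$.
\end{proof}

For the rest of this section, fix an integer $k$ with at least two prime divisors. An \emph{event} of $\Sy$ is a set of solutions of $\Sy$, possibly empty. When we pass to an extension, we identify an event $A$ with the set of solutions whose restrictions lie in $A$. This identification preserves unions, intersections, and differences.

\begin{definition}
An event $A$ is \emph{light} if some neutral extension has $k-1$ bits $y_1,\dots,y_{k-1}$ such that a solution lies in $A$ if and only if some $y_i$ equals 1. We say that these bits \emph{detect} $A$.
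\end{definition}

Light events are those we can destroy, because $y_1+\dots+y_{k-1}$ is nonzero modulo $k$ on $A$ and is 0 elsewhere.

Given two neutral extensions of $\Sy$, we can rename their new variables to be distinct and add both to $\Sy$. The result is a neutral extension of each. Hence a light event stays light in every neutral extension, and finitely many light events can be detected in a common neutral extension.

\begin{lemma}\label{lem:light}
Each of the following holds in every system.
\begin{itemize}
\item[(a)] The event that $k-1$ given bits all equal 1 is light.
\item[(b)] A union of finitely many pairwise disjoint light events is light.
\item[(c)] Let $g$ be a bit, and let $\Omega$ be the event $g=1$. If $A$ and $B$ are light and $B\subseteq A\subseteq\Omega$, then $A\setminus B$ is light.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is Lemma~\ref{lem:and} with $d=k-1$.

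For (b), the empty event is detected by $k-1$ zero forms. If $y_1,\dots,y_{k-1}$ and $y_1',\dots,y_{k-1}'$ detect disjoint events, then $y_i$ and $y_i'$ never both equal 1. So the forms $y_i+y_i'$ are bits, and they detect the union. Now use induction.

For (c), let $C\subseteq\Omega$ be any light event, detected by $y_1,\dots,y_{k-1}$. If $y_i=1$, then $g=1$; so each form $g-y_i$ is a bit. These $k-1$ bits all equal 1 exactly on $\Omega\setminus C$, and hence $\Omega\setminus C$ is light by (a). Using this fact twice, together with (b), we see that
\[
A\setminus B=\Omega\setminus\big((\Omega\setminus A)\cup B\big)
\]
is light.
\end{proof}

\subsection{Properties of Signed Partitions}

Let $\Sy_0$ be the system with variables $x_1,\dots,x_k$ and no constraints, so $w(\Sy_0)=k$. Let $X$ be the event $x_1=\dots=x_k=1$. All events below are contained in $X$, so we can always apply Lemma~\ref{lem:light}(c) with $g=x_1$.

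\begin{definition}
A \emph{signed partition} consists of a neutral extension of $\Sy_0$, a form $L$, and a connected graph $H$. Each vertex $v$ of $H$ has an event $A_v$, a \emph{sign} $\sgn(v)\in\{1,-1\}$, and a \emph{value} $\val(v)\in\Z_k$. We require the following.
\begin{itemize}
\item[(P1)] The events $A_v$ are pairwise disjoint and their union is $X$. Each $A_v$ is the event that some $k$ specified bits all equal 1.
\item[(P2)] At every solution outside $X$ we have $L=x_1+\dots+x_k$. At every solution in $A_v$ we have $L\equiv\val(v)\pmod k$.
\item[(P3)] For each edge $uv$ of $H$, we have $\sgn(u)=-\sgn(v)$ and the event $A_u\cup A_v$ is light.
\end{itemize}
We refer to the signed partition by its graph $H$. Its \emph{charge} $\ch(H)$ is the sum of the signs of the vertices with value 0.
\end{definition}

The \emph{trivial} signed partition has system $\Sy_0$, form $x_1+\dots+x_k$, and a single vertex, with event $X$, sign $1$, and value $0$. Its charge is 1.

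Our first claim extends (P3) from adjacent vertices to all pairs of opposite sign.

\begin{claim}\label{cl:pair}
If $u$ and $v$ are vertices of a signed partition with opposite signs, then $A_u\cup A_v$ is light.
\end{claim}

\begin{proof}
Take a path from $u$ to $v$ in $H$. Signs alternate along it, so we can write it as $v_1v_2\dots v_{2m}$. Applying (P3) and Lemma~\ref{lem:light}(b) to the edges $v_1v_2,\dots,v_{2m-1}v_{2m}$ shows that $\bigcup_{i=1}^{2m}A_{v_i}$ is light. The other edges of the path show that $\bigcup_{i=2}^{2m-1}A_{v_i}$ is light. The difference of these two events is $A_u\cup A_v$, which is light by Lemma~\ref{lem:light}(c).
\end{proof}

To change the charge, we refine the partition. For $c=(c_1,\dots,c_k)\in\Z^k$ and $S\subseteq[k]$, let $c(S)=\sum_{i\in S}c_i$. Let
\[
N(c)=\sum_{\substack{S\subseteq[k]\\ c(S)\equiv0\ (\mathrm{mod}\ k)}}(-1)^{|S|},
\]
where the sum includes $S=\emptyset$.

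\begin{claim}\label{cl:refine}
Let $v$ be a vertex of value 0 in a signed partition $H$, and let $c\in\Z^k$. There is a signed partition $H'$ in which $v$ is replaced by vertices $v_S$, one for each nonempty $S\subseteq[k]$, with
\[
\sgn(v_S)=(-1)^{|S|-1}\sgn(v)\qquad\text{and}\qquad\val(v_S)=c(S)\bmod k,
\]
and all other vertices keep their signs and values. Its charge is $\ch(H)-\sgn(v)N(c)$.
\end{claim}

\begin{proof}
By (P1) and Lemma~\ref{lem:and}, some neutral extension has bits $y_1,\dots,y_k$ such that a solution lies in $A_v$ exactly when some $y_i$ equals 1. We use this extension, with the form $L'=L+\sum_ic_iy_i$. For each nonempty $S\subseteq[k]$, let $A_S$ be the event $\{i:y_i=1\}=S$, and assign it to $v_S$. Every other vertex keeps its event. The events $A_S$ are pairwise disjoint and their union is $A_v$. Outside $A_v$ we have $L'=L$, and on $A_S$ we have $L'\equiv c(S)\pmod k$. So (P2) holds.

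Since $x_1=1$ on $A_v$, each form $x_1-y_i$ is a bit. For nonempty $S$, consider the $k$ bits
\begin{equation}\label{eq:bits}
y_i\quad(i\in S)\qquad\text{and}\qquad x_1-y_i\quad(i\notin S).
\end{equation}
If $y_i=1$ for some $i\in S$, then $x_1=1$. So these bits all equal 1 exactly on $A_S$, which proves (P1). Likewise, if $j\notin S$ and we omit $x_1-y_j$ from~\eqref{eq:bits}, then the remaining $k-1$ bits all equal 1 exactly on $A_S\cup A_{S\cup\{j\}}$. This event is therefore light, by Lemma~\ref{lem:light}(a).

To form $H'$, rename $v$ as $v_{\{1\}}$ and keep all old edges. Add the other vertices $v_S$, and join $v_S$ to $v_{S\cup\{j\}}$ whenever $S\ne\emptyset$ and $j\notin S$. Each $v_S$ has a path to $v_{[k]}$, so $H'$ is connected. The ends of each edge have opposite signs, and we have just checked (P3) for the new edges. It remains to consider an old edge $uv$. Let
\[
B=A_v\setminus A_{\{1\}}=\bigcup_{\emptyset\ne S\subseteq[k]\setminus\{1\}}\big(A_S\cup A_{S\cup\{1\}}\big).
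\]
This union is disjoint, so $B$ is light by Lemma~\ref{lem:light}(b). Hence $A_u\cup A_{\{1\}}=(A_u\cup A_v)\setminus B$ is light by Lemma~\ref{lem:light}(c). This proves (P3).

Finally, the charge loses $\sgn(v)$, and it gains $(-1)^{|S|-1}\sgn(v)$ for each nonempty $S$ with $c(S)\equiv0\pmod k$. The total change is $-\sgn(v)N(c)$.
\end{proof}

We call this operation \emph{refining $v$ by $c$}. The next claim is the only step that requires $k$ to have two prime divisors.

\begin{claim}\label{cl:gcd}
The integers $N(c)$, for $c\in\Z^k$, have greatest common divisor 1.
\end{claim}

\begin{proof}
We work in the ring $\Z[z]/(z^k-1)$, with basis $1,z,\dots,z^{k-1}$. The coefficient of $1$ in $\prod_{i=1}^k(1-z^{c_i})$ is $N(c)$. Let $p$ be a prime dividing $k$, and let $a=z^{k/p}$. Since $(1-a)\sum_{j=0}^{p-1}a^j=0$, we have $(1-a)\sum_{j=0}^{p-1}(1-a^j)=p(1-a)$. Iterating gives
\[
(1-a)\Big(\sum_{j=0}^{p-1}(1-a^j)\Big)^{k-1}=p^{k-1}(1-a).
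\]
The left side expands as a sum of products $\prod_{i=1}^k(1-z^{c_i})$. On the right side, the coefficient of 1 is $p^{k-1}$. So the greatest common divisor divides $p^{k-1}$. This holds for two distinct primes $p$, which proves the claim.
\end{proof}

\begin{claim}\label{cl:zero}
Some signed partition has charge 0.
\end{claim}

\begin{proof}
By Claim~\ref{cl:gcd} we can write $1=\sum_{i=1}^t\eta_iN(c^{(i)})$, where each $\eta_i$ is $1$ or $-1$ and the vectors $c^{(i)}$ need not be distinct. Start with the trivial signed partition, and $t$ times refine some vertex by the zero vector. Since $N(0)=\sum_{S\subseteq[k]}(-1)^{|S|}=0$, the charge stays 1. All values stay 0. Each step replaces a vertex by $2^{k-1}$ vertices of the same sign and $2^{k-1}-1$ of the opposite sign. So we end with at least $t$ vertices of each sign.

Choose distinct vertices $v_1,\dots,v_t$ with $\sgn(v_i)=\eta_i$, and in turn refine each $v_i$ by $c^{(i)}$. By Claim~\ref{cl:refine}, the final charge is $1-\sum_i\eta_iN(c^{(i)})=0$.
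\end{proof}

\subsection{The final step: Cancellation}\label{sec:final}

We now prove Theorem~\ref{thm:main}. By Claim~\ref{cl:zero}, we can fix a signed partition of charge 0; let $L$ be its form. Let $Z$ be the union of the events $A_v$ with $\val(v)=0$. Since the charge is 0, the vertices of value 0 can be split into pairs of opposite sign. So $Z$ is light, by Claim~\ref{cl:pair} and Lemma~\ref{lem:light}(b). Let $\Sy$ be a neutral extension with bits $y_1,\dots,y_{k-1}$ that detect $Z$, and let
\[
L^*=L+y_1+\dots+y_{k-1}.
\]
The system $\Sy$ is a neutral extension of $\Sy_0$, so $w(\Sy)=k$. Fix a nonzero solution of $\Sy$. By neutrality, some $x_i$ equals 1. By (P1) and (P2), we are in one of three cases.
\begin{itemize}
\item[(i)] The solution is not in $X$. Every $y_i$ is 0, so $L^*=x_1+\dots+x_k$, and this lies in $\{1,\dots,k-1\}$.
\item[(ii)] The solution is in $A_v$, where $\val(v)\ne0$. Every $y_i$ is 0, so $L^*\equiv\val(v)\pmod k$.
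\item[(iii)] The solution is in $Z$. Now $L\equiv0\pmod k$, and $y_1+\dots+y_{k-1}$ lies in $\{1,\dots,k-1\}$.
\end{itemize}
In each case $L^*\not\equiv0\pmod k$. So $\Sy$ and $L^*$ satisfy Theorem~\ref{thm:main}. \qed

\section{Divisible Subgraphs: Proofs of Theorems~\ref{thm:divisible} and~\ref{thm:regular}}\label{sec:graphs}
\subsection{From Sequences to Graphs}

A $k$-divisible subgraph contains all or none of the edges at a vertex of degree $k$. So a path of such vertices behaves like a single $0/1$ variable. It also contributes exactly 1 to the weight, however long it is. This lets us encode arbitrary vectors.

\begin{lemma}\label{lem:graph}
Let $k\ge3$, and let $g_1,\dots,g_m$ be a zero-sum free sequence in $\Z_k^r$. Write $g_j=(a_{1j},\dots,a_{rj})$ with $0\le a_{ij}\le k-1$. There is a simple bipartite $k$-free graph $G$ with
\[
|G|=r+2k+2\sum_{i,j}a_{ij}\qquad\text{and}\qquad w(G)=m-(k-1)r-2k(k-1).
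\]
\end{lemma}

\begin{proof}
Begin with isolated vertices $v_1,\dots,v_r$ and two further sets $U$ and $U'$, each of $k$ isolated vertices. For each $j$, let $\sigma_j=\sum_ia_{ij}$. This is positive, since $g_j\ne0$. Add a path $P_j$ on $2\sigma_j$ new vertices, and call its vertices \emph{odd} and \emph{even} alternately. Join each odd vertex of $P_j$ to exactly one of $v_1,\dots,v_r$, so that $v_i$ gets $a_{ij}$ neighbors on $P_j$. Each path vertex now has degree at most 3. Raise its degree to exactly $k$ by joining it to distinct vertices of $U$ if it is odd, and to distinct vertices of $U'$ if it is even.

The resulting graph $G$ is simple and has the stated order. It is bipartite, with one part consisting of $U'$ and the odd vertices. Every edge meets exactly one path $P_j$, and the number of edges meeting $P_j$ is $k|P_j|-(|P_j|-1)=(k-1)|P_j|+1$. Hence $w(G)=m-(k-1)(r+2k)$.

Let $F$ be a $k$-divisible subgraph of $G$. Since $P_j$ is connected and its vertices have degree $k$, the graph $F$ contains all or none of the edges meeting $P_j$. Let $J$ be the set of those $j$ for which it contains all of them. For each $i$ we have $\sum_{j\in J}a_{ij}=d_F(v_i)\equiv0\pmod k$. So $\sum_{j\in J}g_j=0$, which forces $J=\emptyset$. Thus $F$ has no edges.
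\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:divisible}]
By Theorem~\ref{thm:davenport}, the group $\Z_k^{r_0}$ has a zero-sum free sequence of length $(k-1)r_0+1$. With its entries $a_{ij}$ as in Lemma~\ref{lem:graph}, let $n_0=r_0+2\sum_{i,j}a_{ij}$. Given a large $n$, let $t=\lfloor(n-2k)/n_0\rfloor$. Place $t$ copies of the sequence on disjoint sets of coordinates of $\Z_k^{tr_0}$. Lemma~\ref{lem:graph} gives a simple bipartite $k$-free graph with $tn_0+2k$ vertices and weight $t-2k(k-1)$.

Until there are $n$ vertices, add new vertices, each joined to $k-1$ vertices of $U$. This does not change the weight, and the graph stays simple, bipartite, and $k$-free. When $n$ is large, its weight is at least $n/(2n_0)$. So we can take $\varepsilon=1/(2n_0)$.
\end{proof}

We note that $\varepsilon$ in Theorem~\ref{thm:divisible} cannot exceed 1. Jafari~\cite{Jafari} proved that a graph with $k$ edge-disjoint spanning trees has an orientation with any prescribed outdegrees modulo $k$, provided that these sum to the number of edges modulo $k$. Suppose that $G$ has bipartition $(A,B)$ and $\|G\|>k(|G|-1)$. Let $H$ be a minimal nonempty subgraph satisfying the same inequality, and let $e$ be an edge of $H$. By Nash-Williams' theorem on covering by forests~\cite{NW}, the graph $H-e$ is the union of $k$ edge-disjoint spanning trees. So we can direct $e$ from $A$ to $B$ and then orient $H-e$ so that, in $H$, all outdegrees in $A$ and all indegrees in $B$ are multiples of $k$. The edges directed from $A$ to $B$ form a nonempty $k$-divisible subgraph.

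\subsection{Reducing the Maximum Degree}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
By Theorem~\ref{thm:divisible}, there is a bipartite $k$-free graph of positive weight. Suppose it has a vertex $v$ of degree at least $2k$. Apply Lemma~\ref{lem:split}, moving exactly $k$ edges from $v$ to $v'$. The degree of $v$ drops by 1, the new vertices $u$ and $v'$ have degrees $2k-2$ and $2k-1$, and no other degree changes.

After finitely many such steps we reach a bipartite $k$-free graph $G$ with $w(G)>0$ and maximum degree at most $2k-1$. Since $w(G)>0$, its average degree is more than $2k-2$, so its maximum degree is exactly $2k-1$. A $k$-regular subgraph would be nonempty and $k$-divisible, so $G$ has none.
\end{proof}

\section*{Appendix: The Case $k=6$}

When $k=6$, a single refinement gives charge 0. Let $c=(1,1,-1,-1,2,3)$. Exactly ten nonempty sets $S\subseteq[6]$ satisfy $c(S)\equiv0\pmod6$, and we list them in five pairs.
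\[
\begin{array}{l|ccccc}
|S|\text{ even}&\{1,3\}&\{2,4\}&\{2,3\}&\{1,4\}&\{1,2,3,4\}\\[2pt]
|S|\text{ odd}&\{1,5,6\}&\{2,5,6\}&\{1,2,3,5,6\}&\{1,2,4,5,6\}&\{3,4,5\}
\end{array}
\]
Thus $N(c)=1$, so refining the trivial signed partition by $c$ gives charge 0. This refinement uses Lemma~\ref{lem:and} once, with $d=6$, and so adds 60 constraints.

The two sets in each column intersect, and their symmetric difference has size 3. So the corresponding vertices of $H$ are joined by a path with three edges. For this pair, the proof of Claim~\ref{cl:pair} uses Lemma~\ref{lem:and} five times with $d=5$: once for each edge, and twice in Lemma~\ref{lem:light}(c). Each use adds 40 constraints, and disjoint unions add none. Hence the system in Section~\ref{sec:final} has $60+5\cdot5\cdot40=1060$ constraints. The proof of Theorem~\ref{thm:sequence} now gives
\[
D(\Z_6^{1061})\ge5307,\qquad\text{whereas}\qquad D^*(\Z_6^{1061})=5306 .
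\]
We have not tried to minimize the rank.

{\footnotesize
\begin{thebibliography}{99}

\bibitem{Alon} N. Alon, Combinatorial Nullstellensatz, {\it Combin. Probab. Comput.} 8 (1999), 7--29.

\bibitem{AFK} N. Alon, S. Friedland, and G. Kalai, Regular subgraphs of almost regular graphs, {\it J. Combin. Theory Ser. B} 37 (1984), 79--91.

\bibitem{CL} D. W. Cranston and J. Li, Circular flows in planar graphs, {\it SIAM J. Discrete Math.} 34 (2020), 497--519; arXiv:1812.09833.

\bibitem{Frick} F. Frick, Counterexamples to the topological Tverberg conjecture, {\it Oberwolfach Rep.} 12 (2015), 318--321.

\bibitem{GG} W. Gao and A. Geroldinger, Zero-sum problems in finite abelian groups: a survey, {\it Expo. Math.} 24 (2006), 337--369.

\bibitem{GLP} A. Geroldinger, M. Liebmann, and A. Philipp, On the Davenport constant and on the structure of extremal zero-sum free sequences, {\it Period. Math. Hungar.} 64 (2012), 213--225.

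\bibitem{GS} A. Geroldinger and R. Schneider, On Davenport's constant, {\it J. Combin. Theory Ser. A} 61 (1992), 147--152.

\bibitem{Girard} B. Girard, An asymptotically tight bound for the Davenport constant, {\it J. \'Ec. polytech. Math.} 5 (2018), 605--611.

\bibitem{Jafari} A. Jafari, The modular Nash--Williams theorem, arXiv:2610.07034 (2026).

\bibitem{Liu} C. Liu, On the lower bounds of Davenport constant, {\it J. Combin. Theory Ser. A} 171 (2020), 105162.

\bibitem{MW} I. Mabillard and U. Wagner, Eliminating Tverberg points, I. An analogue of the Whitney trick, {\it Proc. 30th Annual Symposium on Computational Geometry} (2014), 171--180.

\bibitem{Mazur} M. Mazur, A note on the growth of Davenport's constant, {\it Manuscripta Math.} 74 (1992), 229--235.

\bibitem{NW} C. St. J. A. Nash-Williams, Decomposition of finite graphs into forests, {\it J. London Math. Soc.} 39 (1964), 12.

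\bibitem{Olson1} J. E. Olson, A combinatorial problem on finite abelian groups, I, {\it J. Number Theory} 1 (1969), 8--10.

\bibitem{Olson2} J. E. Olson, A combinatorial problem on finite abelian groups, II, {\it J. Number Theory} 1 (1969), 195--199.

\bibitem{Ozaydin} M. \"Ozaydin, Equivariant maps for the symmetric group, preprint, University of Wisconsin--Madison (1987).

\bibitem{Thomassen} C. Thomassen, Graph factors modulo $k$, {\it J. Combin. Theory Ser. B} 106 (2014), 174--177.

\end{thebibliography}
}
\end{document}
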